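\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fv}{\mathfrak v}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\gr}{gr}

\title[The sharp prime bound for Morava stabilizer groups]{The cohomology of the Morava stabilizer groups at all heights: the sharp prime bound and the growth of the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $p>n+1$, Ravenel's May spectral sequence computes the mod $p$ cohomology of the height $n$ strict Morava stabilizer group from that of an $n^2$-dimensional Lie algebra. We prove that it collapses if and only if $p\ge 2n-1$, and that the two cohomology rings are isomorphic if $p\ge 3n-2$. This extends to every height, with the optimal bound on $p$, the collapse announced by Salch at height four for $p>5$. We also show that the total rank is $\exp(\Theta(n^2))$ for $p\geq 2n-1$, and we disprove Salch's conjectured formula for it.
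\end{abstract}

\maketitle

\section{Introduction}

Throughout, $n\ge2$, $p>n+1$ is a prime, and $k=\F_p$. Cohomology has coefficients in $k$ unless others are shown. Let $S(n)$ be the Morava stabilizer algebra, so that $H^*(S(n))$ is the cohomology of the strict automorphism group scheme of the height $n$ Honda formal group. Ravenel \cite{R77,R86} constructed an $n^2$-dimensional Lie algebra $L=L(n,n)$ and a multiplicative spectral sequence
\begin{equation}\label{ss}
E_1=H^*(L)\Longrightarrow H^*(S(n)).
\end{equation}
The ring $H^*(L)$ is the cohomology of the explicit finite complex
\[
K=\Lambda(h_{i,j}:1\le i\le n,\ j\in\Z/n),\qquad dh_{i,j}=\sum_{0<l<i}h_{l,j}h_{i-l,j+l}.
\]

\subsection*{Previous results}
Ravenel claimed in \cite{R77} that \eqref{ss} collapses for all $p>n+1$. He withdrew the claim in \cite[\S6.3]{R86} and suggested a possible differential at $(n,p)=(9,11)$. Collapse for $n\le3$ follows from explicit calculation \cite{R86,Y}. Beyond that, the following was known.

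\begin{itemize}
\item Salch \cite{S16} announced that for $n=4$ and $p>5$ the spectral sequence collapses and $H^*(S(4))$ has rank $3440$. The collapse rests on computer calculations not included in that paper, and multiplicative extensions are not resolved. He also conjectured a formula for the rank at all heights.
\item Salch \cite{S23} proved that for each $n$ there is an inexplicit bound on $p$ beyond which \eqref{ss} collapses and $H^*(S(n))\cong H^*(L)$ as rings. He asked for which $(n,p)$ collapse holds \cite[Question 1.1]{S23}, and noted that no nonzero differential with $p>n+1$ was known.
\item The part of $H^*(S(n))$ in internal degree zero, which has rank $2^n$, was computed by Kang and Salch \cite{KS} for $p\gg n$, and by Dotto and Le Hung \cite{DL} for all $p>n+1$.
\end{itemize}
Ardakov has also announced degeneration results, under conditions on $p$, for the analogous spectral sequence of a saturated pro-$p$ group (see \cite[\S1]{DL}). We have not seen that work; compare Remark~\ref{saturable}.

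\subsection*{New results}
Our main theorem answers Salch's question for all $p>n+1$.

\begin{mainthm}\label{A}
Let $n\ge2$ and $p>n+1$.
\begin{enumerate}
\item If $p\ge2n-1$, then \eqref{ss} collapses. There is an isomorphism $H^*(L)\cong H^*(S(n))$ preserving cohomological and internal degrees.
\item If $p\ge3n-2$, this isomorphism can be chosen to be one of rings.
\item If $p<2n-1$, then \eqref{ss} has a nonzero differential, and
\[
\dim H^{p+n-1}(S(n))<\dim H^{p+n-1}(L).
\]
\end{enumerate}
\end{mainthm}

At height four, part (1) proves the collapse announced in \cite{S16} for all $p>5$, without a computer. Part (2) resolves all multiplicative extensions there for $p\ge11$. Part (3) shows that Ravenel's original claim is false, and that it first fails at $(n,p)=(5,7)$.

Define numbers $a_n$ by
\begin{equation}\label{gen}
\mathcal A(t)=\sum_{n\ge0}a_n\frac{t^n}{n!},\qquad
\mathcal A(t)=\sum_{m\ge0}\frac{t^m}{m!}\prod_{i=1}^m\mathcal A(it).
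\end{equation}
The conjecture of \cite[\S4]{S16} is that $\dim H^*(S(n))=2^na_n$ whenever $p>n+1$. This matches the ranks $2,12,152,3440$ at heights one to four. Put
\[
\kappa=\frac2{3\pi}\sum_{j\ge0}\frac{(-1)^j}{(2j+1)^2}=0.19437\ldots.
\]

\begin{mainthm}\label{B}
If $p>n+1$ and $p\ge2n-1$, then
\[
e^{\kappa n^2}\le\dim H^*(S(n))\le n!\,2^{n(n+1)/2}.
\]
Moreover $\dim H^*(S(n))>2^na_n$ for every $n\ge700$ and every prime $p\ge2n-1$. So the conjecture is false.
\end{mainthm}

We do not recompute the rank $3440$ of $H^*(L(4,4))$, and our proofs do not use it. We do not claim that the bounds $3n-2$ and $700$ are optimal.

\subsection*{Method and credits}
There is a unipotent algebraic group $U$ with Lie algebra $L$, and a map from its coordinate ring to $S(n)$. This map, and the observation that surjectivity of $H^*(U)\to H^*(L)$ forces collapse, come from \cite{S23}. We decompose $U$ as $\Ga\times(N\ltimes A)$, with $N$ the unitriangular group and $A$ a vector group. The corresponding semidirect decomposition of the Lie algebra appears in \cite{DL}. Comparing the cohomology of $N$ with that of its Lie algebra in small weights is a classical technique \cite{FP}.

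The new ingredient for (1) and (2) is that the Borel subgroup acts on $A$ from both sides. This larger symmetry makes all obstructions to lifting vanish. For (3) we construct a relation in $H^*(U)$ whose image in $H^*(S(n))$ does not hold in $E_1$. Theorem~\ref{B} uses the Euler characteristic bound of Deninger and Singhof \cite{DS} and the exponential growth of $\prod_{d\le n}(1-q^d)$ on the unit circle, found by Sudler \cite{Su}.

\section{Preliminaries}

\subsection{Cochains on algebraic groups}
Let $V$ be an affine algebraic group over $k$ with Lie algebra $\fv$ and augmentation ideal $k[V]^+$. For a rational $V$-module $M$, let $C(V,M)=M\otimes(k[V]^+)^{\otimes\bullet}$ be the normalized cochain complex, and put $C(V)=C(V,k)$. Differentiation at the identity is a surjective chain map to the Chevalley--Eilenberg complex:
\[
\rho:C(V,M)\to M\otimes\Lambda\fv^*,\qquad
m\otimes f_1\otimes\dots\otimes f_s\mapsto m\otimes df_1\wedge\dots\wedge df_s .
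\]
It respects products and induces $\res:H^*(V,M)\to H^*(\fv,M)$. Overall signs of differentials, which vary between conventions, play no role. We write
\[
\omega(\sigma,\tau)=\frac{(\sigma+\tau)^p-\sigma^p-\tau^p}{p}\in k[\sigma,\tau],
\]
which is a $2$-cocycle on $\Ga$.

\begin{lemma}\label{weights}
Let a torus act on $V$ by automorphisms. Suppose $k[V]$ is a polynomial ring on weight vectors $x_1,\dots,x_d\in k[V]^+$ whose weights lie in an open half-space. Let $M$ be a finite-dimensional $V$-module with a compatible torus action. Then every weight of $H^*(\ker\rho)$ has the form $\mu+p\beta$, where $\mu$ is a weight of $M\otimes\Lambda\fv^*$ and $\beta$ is a nonempty sum of weights of the $x_i$, with repetitions allowed.

Consequently every weight of $H^*(V,M)$ has this form with $\beta$ a possibly empty sum.
\end{lemma}

\begin{proof}
Filter $C(V,M)$ by the order of vanishing at the identity, and filter $M\otimes\Lambda\fv^*$ by exterior degree. Both complexes are finite-dimensional in each weight. The associated graded of $\ker\rho$ is the corresponding kernel for the vector group $\Ga^d$ acting trivially on $M$. So it suffices to treat that case.

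The ring $H^*(\Ga^d)$ is exterior on the classes $x_i^{p^r}$ and polynomial on the classes $\omega(x_i\otimes1,1\otimes x_i)^{p^r}$, for $r\ge0$; here the powers are powers of functions \cite[I.4.27]{J}. The map $\res$ sends $\Lambda(x_1,\dots,x_d)$ isomorphically onto $\Lambda\fv^*$ and kills the other generators. So $H^*(\ker\rho)$ is the tensor product of $M$ with the ideal generated by those other generators. Each of them has weight $p^r$ times the weight of some $x_i$, with $r\ge1$.
\end{proof}

We write $\HH^*$ for hypercohomology.

\begin{lemma}\label{semi}
Let $V=Q\ltimes G$ be a semidirect product of smooth affine groups with Lie algebras $\fq$ and $\fg$. There is a natural isomorphism of $H^*(Q)$-algebras $H^*(V)\cong\HH^*(Q,C(G))$, under which $\res$ is the composite
\[
\HH^*(Q,C(G))\to\HH^*(Q,\Lambda\fg^*)\to\HH^*(\fq,\Lambda\fg^*)=H^*(\fv)
\]
of the maps induced by $\rho$ for $G$ and for $Q$.
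\end{lemma}

\begin{proof}
Put $X=V/Q\cong G$. Let $R^s\subset k[X^{s+1}]$ consist of the functions that vanish when two adjacent arguments agree, with the Alexander--Spanier differential and product. Then $k\to R$ is a $V$-equivariant quasi-isomorphism of differential graded algebras, each $R^s$ is injective as a $G$-module, and $R^G=C(G)$. By the Lyndon--Hochschild--Serre spectral sequence, the ring maps
\[
\HH^*(Q,R^G)\to\HH^*(V,R)\leftarrow H^*(V)
\]
are isomorphisms.

The formula $f_0\otimes\dots\otimes f_s\mapsto f_0\,df_1\cdots df_s$ defines an equivariant chain map from $R$ to the de Rham complex $\Omega(X)$. It is the identity on constants and equals $\rho$ on $G$-invariants. The Chevalley--Eilenberg complex $\Omega(X)\otimes\Lambda\fv^*$ is the complex of $V$-invariant forms on $X\times V$. Pulling back along $v\mapsto(vQ,v)$ maps it to $\Lambda\fv^*$. We obtain a chain map
\[
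C(V,R)\to\Omega(X)\otimes\Lambda\fv^*\to\Lambda\fv^*.
\]
On $C(V)$ this map is $\rho$. On $C(Q,R^G)$ it is the composite $C(Q,C(G))\to C(Q,\Lambda\fg^*)\to\Lambda\fg^*\otimes\Lambda\fq^*$.
\end{proof}

\subsection{The group $U$}
Regard $\Z/n$ as the vertices of an oriented cycle. For $a,b\in\Z/n$, the \emph{arc} $ab$ is the path $a,a+1,\dots,b$ of length $\ell(a,b)\in\{1,\dots,n\}$. In particular $\ell(a,a)=n$. Let $(a,b)$ denote its set of interior vertices. Define an algebraic group $U$ by the coordinate ring and reduced coproduct
\[
k[U]=k[t_{ab}:a,b\in\Z/n],\qquad \bar\Delta t_{ab}=\sum_{c\in(a,b)}t_{ac}\otimes t_{cb}.
\]
Its Lie algebra is $L$. Indeed, with $\xi_{ab}=h_{\ell(a,b),a}$ we have
\[
K=\Lambda(\xi_{ab}),\qquad d\xi_{ab}=\sum_{c\in(a,b)}\xi_{ac}\xi_{cb}.
\]

Both $k[U]$ and $K$ have a multigrading $g=(g_c)_{c\in\Z/n}$. The generators $t_{ab}$ and $\xi_{ab}$ have $g_c=1$ if the arc $ab$ uses the edge from $c$ to $c+1$, and $g_c=0$ otherwise. A homogeneous element has \emph{length} $\sum_cg_c$ and \emph{weight} $\lambda$, where $\lambda_c=g_c-g_{c-1}$. Thus $\xi_{ab}$ has weight $\varepsilon_a-\varepsilon_b$. The internal degree is $-2\sum_c\lambda_cp^c$ modulo $2(p^n-1)$.

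For a monomial of $K$, the number $\lambda_c$ counts the arcs leaving $c$ minus the arcs entering $c$. Hence
\begin{equation}\label{small}
|\lambda_c|\le n-1\quad\text{for every weight $\lambda$ of $K$ and every $c$.}
\end{equation}

\subsection{Results of Ravenel}
We have $S(n)=k[t_1,t_2,\dots]/(t_i^{p^n}-t_i)$. By \cite[4.3.15]{R86},
\begin{align}
\bar\Delta t_i&=\sum_{0<l<i}t_l\otimes t_{i-l}^{p^l}\qquad(i\le n),\label{cop1}\\
\bar\Delta t_{n+1}&=\sum_{0<l\le n}t_l\otimes t_{n+1-l}^{p^l}-\omega(t_1\otimes1,1\otimes t_1)^{p^{n-1}}.\label{cop2}
\end{align}

We also use the following facts from \cite[6.3.1--6.3.5]{R86}, stated for $p>n+1$. The Hopf algebra $S(n)$ has an increasing filtration in which $t_i^{p^j}$ has degree $d_i$, where $d_i=i$ for $i\le n$ and $d_{i+n}=pd_i$. The spectral sequence \eqref{ss} is that of the filtered cobar complex. The Hopf algebra $\gr S(n)$ is dual to the restricted enveloping algebra of a restricted Lie algebra with basis $x_{i,j}$ dual to the $t_i^{p^j}$. The $x_{i,j}$ with $i\le n$ span the Lie subalgebra $L$. The remaining basis elements are central and are, up to sign, the iterated $p$th powers of these. So the restricted enveloping algebra is the ordinary enveloping algebra of $L$, and restriction to $L$ identifies $E_1=H^*(\gr S(n))$ with $H^*(L)$.

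A cobar cocycle of filtration $f$ has a \emph{leading class} in the length $f$ part of $E_1$. Leading classes are permanent cycles and are compatible with products. If the cocycle is a coboundary, its leading class is zero in $E_\infty$.

By \eqref{cop1}, there is a map of Hopf algebras
\[
\varphi:k[U]\to S(n),\qquad t_{ab}\mapsto t_{\ell(a,b)}^{p^a}.
\]
It preserves internal degree and sends length $f$ into filtration $f$. The description of $E_1$ gives:
\begin{quote}
$(*)$ If $u\in H^*(U)$ has length $f$, then $\varphi(u)$ is represented by a cocycle of filtration $f$ with leading class $\res(u)$.
\end{quote}

\section{Collapse and the ring structure}

\begin{prop}\label{lift}
If $p>2(n-1)$, then $\res:H^*(U)\to H^*(L)$ has a linear section preserving all gradings. If $p>3(n-1)$, it has such a section that is a ring homomorphism.
\end{prop}

\begin{proof}
Let $r\in\{1,2\}$ and assume $p>(r+1)(n-1)$.

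\smallskip\noindent\emph{Step 1: decomposing $U$.}
Let $B=T\ltimes N\subset GL_n$ be the upper triangular group, and let $\fn$ be the Lie algebra of $N$. Put $J=\fn+zM_n(k[z])$. Number the vertices $1,\dots,n$. Then $U$ is the group $1+J/zJ$. The coordinate $t_{ab}$ is the $(a,b)$ entry of the constant term if $a<b$, and of the coefficient of $z$ if $a\ge b$. Hence
\begin{equation}\label{decomp}
U=N\ltimes(M_n/\fn),
\end{equation}
where $N$ acts on the vector group $M_n/\fn$ by conjugation.

The matrix unit $e_{nn}$ is fixed modulo $\fn$ under conjugation by $B$, and it has trace $1$. So $M_n/\fn=ke_{nn}\oplus\ker(\mathrm{tr})$ as a $B$-module. Therefore
\[
U\cong\Ga\times U',\qquad U'=N\ltimes A,\qquad A=M_n/(\fn+ke_{nn}).
\]
This decomposition respects the $T$-weight and the degree in $z$, which together determine the multigrading $g$. The degree one generator of $H^*(\mathrm{Lie}\,\Ga)$ lifts to a class of square zero in $H^1(\Ga)$. By the K\"unneth formula, it suffices to treat $U'$.

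Put $\mathcal C=C(A)$, $\mathcal E=\Lambda A^*$ and $\mathcal I=\ker(\rho:\mathcal C\to\mathcal E)$. The differential of $\mathcal E$ is zero. By Lemma~\ref{semi}, we need sections of the two maps
\begin{equation}\label{two}
\HH^*(N,\mathcal C)\to\HH^*(N,\mathcal E)\to\HH^*(\fn,\mathcal E),
\end{equation}
and we need them to be multiplicative when $r=2$.

\smallskip\noindent\emph{Step 2: the first map.}
The space $\fn+ke_{nn}$ is a two-sided ideal in the algebra of upper triangular matrices. So $B\times B$ acts on $A$ by left and right multiplication, and $\mathcal C,\mathcal E,\mathcal I$ are complexes of $B\times B$-modules. They are graded by polynomial degree on $A$, which is the degree in $z$, and each graded piece is a finite-dimensional complex. We work one polynomial degree at a time in the derived category $D$ of rational $B\times B$-modules. We claim that
\begin{equation}\label{vanish}
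\mathrm{Hom}_D(\mathcal E^{\otimes r},\mathcal I[i])=0\quad\text{for all }i.
\end{equation}

Every finite-dimensional $B\times B$-module has a filtration by characters. So it suffices to show that
\[
\mathrm{Ext}^*_{B\times B}(\chi,\chi')=\bigl(H^*(N)\otimes H^*(N)\bigr)_{\chi-\chi'}
\]
vanishes whenever $\chi$ is a weight of $\mathcal E^{\otimes r}$ and $\chi'$ is a weight of $H^*(\mathcal I)$. We use only the weights of the left copy of $T$. We choose signs so that a coordinate on $A$ in row $a$ has left weight $\varepsilon_a$, and the $(a,b)$ coordinate on $N$ has weight $\varepsilon_a-\varepsilon_b$. There are three constraints.
\begin{itemize}
\item The space $A$ has $a$ coordinates in row $a$ for $a<n$, and $n-1$ coordinates in row $n$. So the left component $\mu$ of $\chi$ satisfies $\mu_a\le r(n-1)$ for all $a$.
\item By Lemma~\ref{weights} for $A$, the left component of $\chi'$ is $\nu+p\beta$, with $\nu,\beta\in\Z_{\ge0}^n$ and $\beta\ne0$.
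\item By Lemma~\ref{weights} for $N$, each weight of $H^*(N)$ is $\eta+p\gamma$, with $|\eta_a|\le n-1$ for all $a$, $\gamma\in\Z^n$ and $\sum_a\gamma_a=0$.
\end{itemize}
If the Ext group were nonzero, we would have $\mu=\nu+\eta+p(\beta+\gamma)$. The coordinates of $\beta+\gamma$ have positive sum, so $(\beta+\gamma)_a\ge1$ for some $a$. Then
\[
r(n-1)\ge\mu_a\ge p-(n-1),
\]
contrary to our assumption. This proves \eqref{vanish}.

It follows that composition with $\rho$ is a bijection
\[
\mathrm{Hom}_D(\mathcal E^{\otimes r},\mathcal C)\to\mathrm{Hom}_D(\mathcal E^{\otimes r},\mathcal E).
\]
The case $r=1$ gives a unique morphism $s:\mathcal E\to\mathcal C$ in $D$ with $\rho s=\mathrm{id}$. In polynomial degree zero it is the identity of $k$. The two morphisms
\[
\mathrm{mult}\circ(s\otimes s),\ \ s\circ\mathrm{mult}\ :\ \mathcal E\otimes\mathcal E\to\mathcal C
\]
agree after composition with $\rho$. When $p>3(n-1)$, the case $r=2$ shows that they are equal.

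Now restrict $s$ to the diagonal copy of $B$ and apply $\HH^*(N,-)$. This gives a section of the first map in \eqref{two} that preserves the $T$-weight and the degree in $z$. It is multiplicative when $r=2$.

\smallskip\noindent\emph{Step 3: the second map.}
Each weight of $\mathcal E\otimes\Lambda\fn^*$ is a weight of $K$, so it satisfies \eqref{small}. A nonempty sum of positive roots has a positive coordinate. By Lemma~\ref{weights}, every weight in the cohomology of
\[
\ker\bigl(C(N,\mathcal E)\to\mathcal E\otimes\Lambda\fn^*\bigr)
\]
therefore has a coordinate at least $p-(n-1)>r(n-1)$. So the second map in \eqref{two} is an isomorphism in every weight $\lambda$ with $\max_a|\lambda_a|\le r(n-1)$.

These weights include all weights of the target. Inverting the map in each weight of the target defines a graded section $s'$. Let $r=2$, and let $u,v$ be homogeneous classes in the target. The classes $s'(u)s'(v)$ and $s'(uv)$ have the same image, and they lie in a weight with $\max_a|\lambda_a|\le2(n-1)$. So they are equal.
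\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}(1) and (2)]
By Proposition~\ref{lift} and $(*)$, every class in $E_1$ is a permanent cycle. So \eqref{ss} collapses. Compose the section of Proposition~\ref{lift} with $\varphi$. The result is a filtered map $H^*(L)\to H^*(S(n))$ that preserves cohomological and internal degrees. By $(*)$, it induces the identity $E_1\to E_\infty$ on associated graded spaces, so it is an isomorphism. It is a ring homomorphism if $p>3(n-1)$.
\end{proof}

\section{A nonzero differential}

In this section $n+2\le p\le2n-3$. As $p$ is odd, this is the range of Theorem~\ref{A}(3). Number the vertices $0,1,\dots,n-1$, and put
\[
W=\{2,\dots,n-1\},\qquad m=p-n+2,
\]
so that $4\le m\le n-1$. Consider the monomials
\[
x=\prod_{w\in W}\xi_{w1}\xi_{w2}\cdot\prod_{v=2}^m\xi_{0v},\qquad
y=\prod_{w\in W}\xi_{w0}\xi_{w2}\cdot\prod_{v=2}^m\xi_{1v}.
\]
Both have cohomological degree $2(n-2)+(m-1)=p+n-3$.

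The coordinate $t_{01}$ is a homomorphism $U\to\Ga$. Let $G$ be its kernel, and let $Q\cong\Ga$ be the subgroup on which all other coordinates vanish. Then $U=Q\ltimes G$ and $\Lambda\fg^*=K/(\xi_{01})$. We write $[\omega]$ both for the class of $\omega$ in $H^2(Q)$ and for its inflation to $H^2(U)$.

\begin{prop}\label{relation}
The monomial $y$ is a cocycle of $K$. There is a class $\tilde y\in H^*(U)$ of the same multidegree with $\res(\tilde y)=[y]$ and $[\omega]\,\tilde y=0$.
\end{prop}

\begin{proof}
\emph{Step 1: $x$ is a cocycle in $\Lambda\fg^*$.}
We check that each term in the differential of each factor of $x$ contains either $\xi_{01}$ or another factor of $x$.
\begin{itemize}
\item In a term $\xi_{wc}\xi_{c1}$ of $d\xi_{w1}$, either $c=0$, or $c\in W\setminus\{w\}$ and $\xi_{c1}$ is another factor.
\item In a term $\xi_{wc}\xi_{c2}$ of $d\xi_{w2}$, either $c=1$ and $\xi_{w1}$ is another factor, or $c\ne1$ and $\xi_{c2}$ is another factor.
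\item In a term $\xi_{0c}\xi_{cv}$ of $d\xi_{0v}$, either $c=1$, or $2\le c<v$ and $\xi_{0c}$ is another factor.
\end{itemize}

\smallskip\noindent\emph{Step 2: a relation in $\HH^*(Q,\Lambda\fg^*)$.}
The group $Q$ acts on $\fg$ by conjugation with an elementary matrix. For a suitable sign of the parameter $\tau\in Q$, its action on $\Lambda\fg^*$ satisfies
\[
\xi_{w1}\mapsto\xi_{w1}+\tau\xi_{w0},\qquad \xi_{0w}\mapsto\xi_{0w}-\tau\xi_{1w}\qquad(w\in W),
\]
and fixes $\xi_{w0}$, $\xi_{1w}$ and $\xi_{w2}$ for $w\in W$. Exactly $(n-2)+(m-1)=p-1$ factors of $x$ are moved. Hence
\[
\tau\cdot x=\sum_{i=0}^{p-1}\tau^ix_i,\qquad x_{p-1}=\pm y.
\]
All the $x_i$ are cocycles in $\Lambda\fg^*$, because $Q$ acts by chain maps. Also $y$ is $Q$-invariant, so it is a cocycle of $K$ and defines a class $[y]_Q\in\HH^*(Q,\Lambda\fg^*)$.

Let $M\subset k[t]$ be the space of polynomials of degree less than $p$, with $Q$ acting by translation. Define a linear map $M\to\Lambda\fg^*$ by
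\[
\binom{p-1}{i}t^{p-1-i}\mapsto x_i\qquad(0\le i\le p-1).
\]
It sends $(t+\tau)^{p-1}$ to $\tau\cdot x$ identically in $\tau$, so it is $Q$-equivariant. It takes values in cocycles and sends $1$ to $\pm y$.

The polynomial $\omega(t,\tau)$ has degree $p-1$ in $t$, so $\tau\mapsto\omega(t,\tau)$ is a $1$-cochain with values in $M$. Its coboundary is
\[
\omega(t+\sigma,\tau)-\omega(t,\sigma+\tau)+\omega(t,\sigma)=\omega(\sigma,\tau).
\]
Thus $[\omega]\cdot1=0$ in $H^2(Q,M)$. It follows that $[\omega]\,[y]_Q=0$.

\smallskip\noindent\emph{Step 3: lifting the relation to $U$.}
In each of $C(G)$ and $\Lambda\fg^*$, take the sum of the multigraded pieces with $g_c=g_c(y)$ for all $c\ne0$. Call these summands $C'$ and $\Lambda'$. Since $t_{01}$ has $g_c=0$ for all $c\ne0$, they are direct summands as complexes of $Q$-modules. We claim that $\rho:C'\to\Lambda'$ is a quasi-isomorphism.

Suppose not, and apply Lemma~\ref{weights} to $G$ with the torus defining the multigrading $g$. We obtain a monomial $\mu$ of $\Lambda\fg^*$, and a nonempty sum $\beta$ of multidegrees of arcs other than $01$, such that
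\[
g_c(y)=g_c(\mu)+p\beta_c\qquad\text{for all }c\ne0.
\]
Every arc other than $01$ uses an edge other than $0\to1$, so $\beta_c>0$ for some $c\neq0$. The factors of $y$ that use the edge $1\to2$ are the $\xi_{w2}$ and the $\xi_{1v}$. So $g_1(y)=p-1$, which forces $\beta_1=0$.

Let $a\in W$ be minimal with $\beta_a>0$. Then $\beta_{a-1}=0$, and \eqref{small} gives
\[
\lambda_a(y)=\lambda_a(\mu)+p\beta_a\ge p-(n-1)\ge3.
\]
But only two arcs of $y$ start at $a$, so $\lambda_a(y)\le2$. This contradiction proves the claim.

Hence $\HH^*(Q,C')\to\HH^*(Q,\Lambda')$ is a multigraded isomorphism of $H^*(Q)$-modules. Let $\tilde y$ be the preimage of $[y]_Q$. By Lemma~\ref{semi}, it is a class in $H^*(U)$ with $\res(\tilde y)=[y]$. By Step 2, $[\omega]\,\tilde y=0$.
\end{proof}

Next we identify $\varphi[\omega]$. Raise \eqref{cop2} to the $p$th power and use $t_1^{p^n}=t_1$:
\[
\bar\Delta(t_{n+1}^p)=\Gamma-\omega(t_1\otimes1,1\otimes t_1),\qquad
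\Gamma=\sum_{c\in\Z/n}\varphi(t_{1c})\otimes\varphi(t_{c2}).
\]
Since $\varphi(t_{01})=t_1$, the cochain $\Gamma$ is a cocycle representing $\varphi[\omega]$. For every $c$ we have $\ell(1,c)+\ell(c,2)=n+1$. So $\Gamma$ has filtration $n+1$, and its leading class is represented by
\[
\theta=\sum_{c\in\Z/n}\xi_{1c}\xi_{c2}\in K.
\]

\begin{lemma}\label{nonzero}
The class $[\theta y]\in H^{p+n-1}(L)$ is nonzero.
\end{lemma}

\begin{proof}
For every $c\ne0$, the generator $\xi_{c2}$ is a factor of $y$. So $\theta y=\xi_{10}\xi_{02}\,y$. Put
\[
F=\{0,2\},\qquad F'=\{1,3,4,\dots,n-1\},\qquad \Theta=\prod_{a\in F',\,b\in F}\xi_{ab}.
\]
Then
\begin{equation}\label{product}
\theta y=\pm\,\Theta\cdot(\xi_{02}\xi_{20}\xi_{22})\cdot\prod_{v=3}^m\xi_{1v}.
\end{equation}

Let $K_F$ and $K_{F'}$ be the complexes defined like $K$, but on the cyclically ordered sets $F$ and $F'$. Consider the direct summand of $K$ on which $\lambda_0+\lambda_2=-2(n-2)$. Its monomials are exactly those that contain every arc from $F'$ to $F$ and no arc from $F$ to $F'$.

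We have $d\Theta=0$, because each term in the differential of a factor of $\Theta$ contains another factor of $\Theta$. If $a,b$ lie in one of the two sets and $c$ lies in the other, then $\Theta\,\xi_{ac}\xi_{cb}=0$. So multiplication by $\Theta$ identifies this summand, up to a shift, with the complex $K_F\otimes K_{F'}$. It remains to show that the last two factors in \eqref{product} represent nonzero classes in $K_F$ and $K_{F'}$.

In $K_F$ we have $d\xi_{02}=d\xi_{20}=0$ and $d\xi_{00}=-d\xi_{22}=\xi_{02}\xi_{20}$. The coboundaries of degree $3$ are the multiples of $\xi_{02}\xi_{20}(\xi_{00}+\xi_{22})$. So the cocycle $\xi_{02}\xi_{20}\xi_{22}$ is not a coboundary.

In $K_{F'}$ the monomial $\prod_{v=3}^m\xi_{1v}$ is a cocycle, since the interior vertices of the arc $1v$ are $3,\dots,v-1$. It has degree $m-2$ and $\lambda_1=m-2$. No monomial of degree $m-3$ has $\lambda_1=m-2$, so it is not a coboundary.
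\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}(3)]
By $(*)$, the class $\varphi(\tilde y)$ is represented by a cocycle $Y$ with leading class $[y]$. The cocycle $\Gamma Y$ has leading class $[\theta y]$, which is nonzero in $E_1$ by Lemma~\ref{nonzero}. But $\Gamma Y$ represents $\varphi([\omega]\,\tilde y)$, which is zero by Proposition~\ref{relation}. So $[\theta y]$ is zero in $E_\infty$. Thus a nonzero differential lands in cohomological degree $p+n-1$, and the inequality of dimensions follows.
\end{proof}

\begin{remark}\label{saturable}
Let $\mathfrak m$ be the maximal ideal of the maximal order in the division algebra of invariant $1/n$ over $\mathbb Q_p$. For $p>n+1$, the group $1+\mathfrak m$ is saturated in Lazard's sense, with Lie lattice $\mathfrak m$ (see \cite{P} for a general treatment). After extending scalars to $\F_{p^n}$, its continuous mod $p$ cohomology agrees with $H^*(S(n))$ \cite[\S6.2]{R86}, and the Lie algebra $\mathfrak m/p\mathfrak m$ agrees with $J/zJ=L$. So Theorem~\ref{A}(3) gives saturated groups whose mod $p$ cohomology is strictly smaller than that of their Lie algebras. The comparison theorem of \cite{GGG} for solvable saturable groups therefore does not extend to all saturable groups.
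\end{remark}

\section{The growth of the rank}

\begin{proof}[Proof of Theorem~\ref{B}]
By Theorem~\ref{A}(1), $\dim H^*(S(n))=\dim H^*(L)$.

\smallskip\noindent\emph{Upper bound.}
By \eqref{decomp}, $H^*(L)=H^*(\fn,\Lambda(M_n/\fn)^*)$. The coefficient module has a filtration with $2^{n(n+1)/2}$ trivial one-dimensional quotients. Kostant's theorem holds in characteristic $p>n$ \cite[Theorem 2.5]{FP} and gives $\dim H^*(\fn)=n!$. The bound follows.

\smallskip\noindent\emph{Lower bound.}
The complex $K$ has $n$ generators of each length $1,\dots,n$. Its Euler characteristic, graded by length, is
\[
\sum_{s,f}(-1)^s\dim H^s(L)_f\,q^f=\prod_{d=1}^n(1-q^d)^n .
\]
For $|q|=1$, the left side has absolute value at most $\dim H^*(L)$. Take $q=e^{2\pi i\delta}$, where $(n+\frac12)\delta=\frac34$, and put $\psi(u)=\log(2\sin\pi u)$. Then
\[
\log\dim H^*(L)\ge n\sum_{d=1}^n\psi(d\delta).
\]

The function $\psi$ is concave on $(0,1)$, so its value at the midpoint of an interval is at least its mean on that interval. It is increasing on $(0,\frac12)$ with integral zero there, so $\int_0^{\delta/2}\psi\le0$. Hence
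\[
\sum_{d=1}^n\psi(d\delta)\ge\frac1\delta\int_{\delta/2}^{3/4}\psi\ge\frac1\delta\int_0^{3/4}\psi .
\]
The Fourier series $\psi(u)=-\sum_{j\ge1}\cos(2\pi ju)/j$ gives
\[
\int_0^{3/4}\psi=\frac1{2\pi}\sum_{j\ge0}\frac{(-1)^j}{(2j+1)^2}=\frac{3\kappa}4.
\]
Therefore $\log\dim H^*(L)\ge\kappa\,n(n+\frac12)\ge\kappa n^2$.

\smallskip\noindent\emph{Comparison with the conjecture.}
Put $\alpha_n=a_n/n!$. Equation \eqref{gen} says that $\alpha_0=1$ and, for $n\geq1$,
\[
\alpha_n=\sum_{m=1}^n\frac1{m!}\sum_{j_1+\dots+j_m=n-m}\ \prod_{i=1}^m i^{j_i}\alpha_{j_i}.
\]
Define $\beta_n$ by the same recursion with the factors $i^{j_i}$ omitted. Their generating function satisfies $\beta(t)=e^{t\beta(t)}$, so $\beta_n=(n+1)^{n-1}/n!$ by Lagrange inversion.

Every positive integer $m$ satisfies $m\le3^{m/3}$. So for $j_1+\dots+j_m=n-m$,
\[
\prod_{i=1}^m i^{j_i}3^{j_i^2/6}\le3^{m(n-m)/3+(n-m)^2/6}=3^{(n^2-m^2)/6}\le3^{n^2/6}.
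\]
By induction, $\alpha_n\le3^{n^2/6}\beta_n$. Since $(\log3)/6<0.1832$, we get
\[
2^na_n\le2^n(n+1)^{n-1}3^{n^2/6}\le(2n+2)^n\,e^{0.1832\,n^2}.
\]
Finally, $\kappa>0.1943$, and $0.0111\,n>\log(2n+2)$ for $n\ge700$. For these $n$ we conclude that $\dim H^*(S(n))\ge e^{\kappa n^2}>2^na_n$.
\end{proof}

\begin{thebibliography}{GGG}

\bibitem[DS]{DS} C. Deninger and W. Singhof, \emph{On the cohomology of nilpotent Lie algebras}, Bull. Soc. Math. France 116 (1988), 3--14.

\bibitem[DL]{DL} A. Dotto and B. V. Le Hung, \emph{Cohomology of $p$-adic Chevalley groups}, arXiv:2507.13500.

\bibitem[FP]{FP} E. M. Friedlander and B. J. Parshall, \emph{Cohomology of infinitesimal and discrete groups}, Math. Ann. 273 (1986), 353--374.

\bibitem[GGG]{GGG} O. Garaialde Oca\~na, J. Gonz\'alez-S\'anchez and L. Guerrero-S\'anchez, \emph{Cohomology of solvable saturable pro-$p$ groups and Lie algebras}, arXiv:2507.18163.

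\bibitem[J]{J} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[KS]{KS} M. B. Kang and A. Salch, \emph{The mod $p$ cohomology of the Morava stabilizer group at large primes}, arXiv:2410.24171.

\bibitem[P]{P} C. Perdue, \emph{On the saturability of $p$-adic Lie groups}, arXiv:2610.13877.

\bibitem[R77]{R77} D. C. Ravenel, \emph{The cohomology of the Morava stabilizer algebras}, Math. Z. 152 (1977), 287--297.

\bibitem[R86]{R86} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

\bibitem[S16]{S16} A. Salch, \emph{The cohomology of the height four Morava stabilizer group at large primes}, arXiv:1607.01108.

\bibitem[S23]{S23} A. Salch, \emph{Ravenel's May spectral sequence collapses immediately at large primes}, arXiv:2312.17185.

\bibitem[Su]{Su} C. Sudler, \emph{An estimate for a restricted partition function}, Quart. J. Math. Oxford (2) 15 (1964), 1--10.

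\bibitem[Y]{Y} A. Yamaguchi, \emph{The structure of the cohomology of Morava stabilizer algebra $S(3)$}, Osaka J. Math. 29 (1992), 347--359.

\end{thebibliography}

\end{document}
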